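\documentclass[envcountsame,runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\spnewtheorem{clm}[theorem]{Claim}{\bfseries}{\itshape}
\newcommand{\Trip}{\mathit{Trip}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\vars}{\operatorname{vars}}
\newcommand{\Safe}{\mathcal{S}}
\newcommand{\conf}[2]{C^{#1}_{\mathit{#2}}}

\begin{document}
\title{Restarts Add Exponential Power to CDCL Solvers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Conflict-Driven Clause Learning (CDCL) solvers with non-deterministic branching and restarts polynomially simulate general resolution. Whether they can do so without restarts is a long-standing question. The known separations handicap the solver with random values, a fixed branching heuristic or a weak learning scheme.

We answer the question in the negative for standard CDCL solvers, which never branch past a falsified clause. First, we give formulas in $n$ variables with polynomial-size resolution refutations on which every run without restarts learns $2^{\Omega(n)}$ clauses. This holds for every branching strategy and asserting learning scheme, with backtracking or backjumping, and the bound is optimal. For formulas and refutations of constant width we obtain $2^{n^{1-\varepsilon}}$. Second, we prove a $2^{\Omega(n)}$ separation for drunk backjumping solvers on satisfiable formulas. Third, we show that the answer is reversed if the solver may ignore falsified clauses: the proof system regWRTI simulates general resolution on $k$-CNF formulas for every fixed $k$.
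\end{abstract}

\section{Introduction}

CDCL solvers routinely decide very large industrial instances of the satisfiability problem, and proof complexity supplies the best account we have of their strength. Pipatsrisawat and Darwiche~\cite{PD} and Atserias, Fichte and Thurley~\cite{AFT} showed that a CDCL solver with non-deterministic branching is polynomially equivalent to general resolution. Their simulations restart again and again. Whether the restarts are needed has been studied since the first analyses of clause learning as a proof system~\cite{BKS,VG,BHJ}, and the question has remained open~\cite{MPR,Merge,BT}.

Li, Fleming, Vinyals, Pitassi and Ganesh~\cite{Li} gave the first separations between solvers with and without restarts. Their main theorem concerns a \emph{drunk} solver, which chooses variables freely but values at random, and which undoes one decision per conflict. Restarts reduce its running time on certain satisfiable formulas in $n$ variables from $2^{\Omega(n/\log n)}$ to a polynomial. They also give separations for VSIDS branching and, following an observation of Robere, for a scheme that learns the negation of all current decisions. Each of these results exploits a weak heuristic, and none applies to a solver that branches optimally and learns in the usual way.

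\subsection{Contributions}

We show that restarts are needed however good the heuristics are.

\begin{enumerate}
\item We construct unsatisfiable formulas in $n$ variables that CDCL with restarts refutes in polynomial time, while \emph{every} run without restarts learns $2^{\Omega(n)}$ clauses. Hence CDCL without restarts does not simulate resolution. A constant-width version requires $2^{n^{1-\varepsilon}}$ clauses without restarts, although with restarts it is easy even if all decisions are random. (See Section~\ref{sec:main}.)

\item We strengthen the drunk separation of~\cite{Li} on satisfiable formulas. It now holds for backjumping as well as backtracking, with lower bound $2^{\Omega(n)}$. (See Section~\ref{sec:drunk}.)

\item The lower bounds use the fact that a solver does not keep branching once an input clause is falsified. We prove that this assumption cannot be dropped. The system regWRTI of Buss, Hoffmann and Johannsen~\cite{BHJ}, which captures restart-free solvers that may keep branching, simulates resolution on $k$-CNF formulas for every fixed $k$. (See Section~\ref{sec:sim}.)
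\end{enumerate}

\section{Definitions and Preliminaries}

Logarithms are to base 2. Clauses are non-tautological sets of literals, and tautologies are omitted from any formula we define. A \emph{restriction} is a consistent set of literals, viewed as a partial assignment. We write $F[\rho]$ for $F$ restricted by $\rho$, and $\neg C$ for the set of negations of the literals in $C$. The \emph{length} of a resolution derivation is its number of clauses, and its \emph{width} is the size of its largest clause. We use weakening freely, since removing it from a refutation increases neither measure.

A clause is \emph{unit} under $\rho$ if one of its literals is unassigned and the others are false. A restriction is \emph{stable} for a set of clauses $\Gamma$ if no clause of $\Gamma$ is unit or falsified under it. Unit propagation that starts inside a stable restriction stays inside it. A clause $C$ is a \emph{RUP consequence} of $\Gamma$ if unit propagation from $\neg C$ falsifies a clause of $\Gamma$. Equivalently, no restriction that is stable for $\Gamma$ falsifies $C$. Conflict analysis, with or without clause minimization, produces RUP consequences of the clause database.

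\section{Solver Configurations Considered}\label{sec:model}

\subsection{Standard Configurations}

Following~\cite{Li}, we write $\conf{E,R}{A,B}$ for the CDCL solver with variable selection $A$, value selection $B$ and backtracking scheme $E$. The superscript $R$ is present if the solver may restart, that is, erase its trail and keep its learned clauses. A selection scheme is non-deterministic (ND) or uniformly random (RD). After a conflict, backtracking ($T$) undoes the last decision, and backjumping ($J$) returns to the second highest decision level in the learned clause. We write $*$ for either scheme.

These solvers propagate to saturation before each decision. At each conflict they learn an \emph{asserting} clause: a RUP consequence that is falsified by the trail and has exactly one literal from the last decision level. A conflict with no decision on the trail yields the empty clause. Our upper bounds hold for every asserting learning scheme and assume that no clause is deleted.

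\subsection{Restart-free Runs}

We prove the lower bounds in a more permissive model, given as a transition system in the style of~\cite{NOT}. A \emph{trail} is a sequence of literals on distinct variables, some of them marked as decisions. Prefixes of a trail retain these marks. The \emph{database} consists of the input formula $F$ and all clauses learned so far. A trail $\pi$ \emph{forces} an unassigned literal $\ell$ if $\pi\cup\{\neg\ell\}$ falsifies a clause of the database.

\begin{definition}[Restart-free run]\label{def:run}
A restart-free run on $F$ starts with the empty trail and applies the following steps in any order.
\begin{description}
\item[Decide.] Append an unassigned literal, marked as a decision.
\item[Propagate.] Append, unmarked, a literal that the trail forces.
\item[Backjump.] Replace the trail $\pi\,d\,\pi'$ by $\pi\,\ell$, where $d$ is a decision, $\pi$ forces $\ell$, and $\ell$ is unmarked.
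\item[Learn.] Add a RUP consequence $C$ of the database that is falsified by the trail, provided that
\begin{itemize}
\item[$(\star)$] some prefix of the trail falsifies no clause of $F$ and falsifies all but at most one literal of $C$.
\end{itemize}
\end{description}
The run is a \emph{refutation} if it learns the empty clause.
\end{definition}

An asserting clause satisfies $(\star)$ as long as the solver makes no decision while an input clause is falsified: take the prefix before the last decision. Thus Definition~\ref{def:run} covers $\conf{T}{A,B}$ and $\conf{J}{A,B}$ for all $A$ and $B$, all asserting learning schemes and all orders of propagation. Non-asserting clauses also satisfy $(\star)$ if the solver stops extending the trail at the first falsified clause: take the trail without its last literal. A run may learn many clauses per conflict. It need never use a learned clause, so clause deletion is covered too. Preprocessing and inprocessing are not part of the model.

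\section{Separation for Non-deterministic CDCL with and without Restarts}\label{sec:main}

We introduce the \emph{tripwire formulas} on variables $x_1,\dots,x_n$. Throughout, $n$ is sufficiently large and $c$ is a multiple of 20 with $160\le c\le 20\lceil\log n\rceil$. Put
\[
H=n^2+4n^3,\quad W=\lfloor 2^{-20}n^{1-70/c}\rfloor,\quad r=\frac{420W}{c},\quad K=\Big\lfloor\frac{W^2}{8n}\Big\rfloor .
\]
Then $K=\Omega(n^{1-140/c})$, with an absolute constant. The formulas have three ingredients.

\smallskip\noindent{\bf Pyramid.} The vertices are the pairs $(i,j)$ of non-negative integers whose \emph{depth} $i+j$ is at most $H$. The root is $(0,0)$. A vertex $(i,j)$ of depth less than $H$ has successors $(i+1,j)$ and $(i,j+1)$. A \emph{path} always runs from the root to depth $H$.

\smallskip\noindent{\bf Bands.} Cut the depths $n^2,\dots,H-1$ into $n$ consecutive \emph{tiers}, and each tier into $2n$ \emph{bands} of $2n$ consecutive depths. In each tier, label the bands bijectively with the $2n$ literals.

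\smallskip\noindent{\bf Gates.} Each vertex has a \emph{plain} gate and a \emph{wired} gate. Each gate $u$ reads a set $B_u$ of $c$ variables. Its set of literals $L_u$ consists of these variables if $u$ is plain, and of their negations if $u$ is wired. A gate is true if more than $c/2$ of its literals are true, and a vertex is \emph{active} if at least one of its gates is true. Writing $B(Q)=\bigcup_{u\in Q}B_u$, we require
\begin{equation}\label{eq:exp}
|B(Q)|\ge \tfrac{9}{10}c|Q|\qquad\text{for every set $Q$ of at most $r$ gates.}
\end{equation}

Independent uniformly random sets $B_u$ satisfy (\ref{eq:exp}) with probability at least $2/3$. To see this, reveal the $cs$ variables of $s\le r$ given gates one at a time. Each repeats an earlier one with conditional probability at most $cr/n\le 2^{-10}n^{-70/c}$. So at least $cs/10$ repetitions occur with probability at most $2^{cs}(2^{-10}n^{-70/c})^{cs/10}=n^{-7s}$. There are at most $n^7/4$ gates, and $\sum_{s\ge1}4^{-s}=1/3$. Fix sets that satisfy (\ref{eq:exp}).

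\begin{definition}[Tripwire formulas]
$\Trip_{n,c}$ consists of the following constraints.
\begin{description}
\item[Root.] The root is active.
\item[Step.] Every active vertex of depth less than $H$ has an active successor.
\item[Bottom.] Every vertex of depth $H$ is inactive.
\item[Tripwire.] $\bigwedge M\Rightarrow\ell$, for every wired gate $u$ in a band labelled $\ell$ and every $M\subseteq L_u$ with $|M|=c/4$.
\end{description}
The first three kinds are written vertex by vertex, with one clause for each falsifying assignment to all the variables of the gates involved. The formula $\Trip^+_{n,c}$ is obtained by replacing each bottom clause $C$ with the clauses $C\vee x_1,\dots,C\vee x_n$.
\end{definition}

$\Trip_{n,c}$ has $2^{O(c)}n^6$ clauses, each with between $c/4$ and $6c$ literals. Resolution refutes it by showing, from the bottom up, that every vertex is inactive. This refutation does not use the tripwires.

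The tripwires matter to a solver with a decision $d$ on its trail. In a band labelled $\neg d$, it reaches a conflict long before it has made a wired gate true. It can cross the band by using the tripwire clauses, but what it learns in this way contains $\neg d$ and is worthless once $d$ is flipped. So a decision that is later flipped allows lasting progress only as far as the next such band. The proof will show that there are too many tiers for this to suffice.

\begin{theorem}\label{thm:main}
The formula $\Trip_{n,c}$ has a resolution refutation of width $6c$ and length $2^{O(c)}n^6$, and the following hold.
\begin{enumerate}
\item $\conf{*,R}{ND,ND}$ refutes it in polynomial time. Except with exponentially small probability, so does $\conf{*,R}{ND,RD}$, and for fixed $c$ so does $\conf{*,R}{RD,RD}$.
\item Every restart-free refutation of it learns at least $2^K=2^{\Omega(n^{1-140/c})}$ clauses. In particular, this holds for $\conf{T}{ND,ND}$ and $\conf{J}{ND,ND}$.
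\end{enumerate}
\end{theorem}

For $c=20\lceil\log n\rceil$ the lower bound is $2^{\Omega(n)}$. This is optimal up to the constant in the exponent, since the standard configurations halt after $2^{O(n)}$ conflicts on every formula. For any $\varepsilon>0$, a large constant $c$ gives $2^{n^{1-\varepsilon}}$.

\subsection{Upper Bound on Tripwire Formulas via Restarts}

We use the absorption argument of~\cite{PD,AFT}, and include it in the form we need. A clause is \emph{absorbed} if it is neither unit nor falsified under any restriction that is stable for the database. Input clauses are absorbed, and an absorbed clause remains so as the database grows.

\begin{lemma}\label{lem:absorb}
Fix a resolution derivation from $F$ of length $L$ and width $w$. While some clause of it is not absorbed, there is a sequence of at most $w$ decisions which, made after a restart, leads to a conflict. These sequences can be chosen so that all clauses are absorbed once $wnL$ of them have been carried out, whatever else is learned in between.
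\end{lemma}

\begin{proof}
Let $C$ be the first clause that is not absorbed. A restriction that falsifies $C$ makes one of its premises unit or false, so it is not stable. Hence $C$ is unit under some stable $\tau$, say with unassigned literal $\ell$.

After a restart, decide in turn those literals of $\sigma=\neg(C\setminus\{\ell\})$ that are still unassigned. The trail stays inside $\tau$ and ends as the closure of $\sigma$ under unit propagation. Now decide $\neg\ell$. A conflict follows, because no stable restriction falsifies $C$. The asserting clause that is learned is unit under the old closure of $\sigma$, so that closure grows or becomes contradictory. Each pair $(C,\ell)$ is therefore used at most $n$ times. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}, upper bounds]
The clauses saying that a vertex is inactive follow from its step clauses and the clauses saying that its successors are inactive. At most $6c$ variables are involved, so the derivation has width $6c$ and length $2^{O(c)}$. Working up to the root gives the refutation.

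Apply Lemma~\ref{lem:absorb} with $w=6c$, restarting after every conflict. Given any history, the three solvers make the required decisions with probability $1$, at least $2^{-w}$, and at least $(2n)^{-w}$, respectively. By a Chernoff bound, polynomially many rounds suffice except with exponentially small probability. Once the empty clause is absorbed, there is no stable restriction, and unit propagation alone finds a conflict. \qed
\end{proof}

\subsection{Lower Bound on Tripwire Formulas without Restarts}

In this subsection $F$ is either $\Trip_{n,c}$ or $\Trip^+_{n,c}$. The following definition records how a decision limits what can be learned beneath it.

\begin{definition}
A clause $C$ \emph{respects} a literal $d$ if some restriction contains $d$, falsifies no clause of $F$, and falsifies all but at most one literal of $C$. A sequence of clauses has \emph{$m$ phases against} a restriction $\beta$ if it can be cut into $m$ consecutive blocks so that, for each $j$, all clauses of block $j$ respect one literal $d_j$ with $\neg d_j\in\beta$.
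\end{definition}

The main technical lemma provides a rich family of restrictions that cannot be refuted in few phases, even after two arbitrary literals are added.

\begin{lemma}\label{lem:key}
There are families of restrictions $\Safe_0\subseteq\dots\subseteq\Safe_K$ with the following properties.
\begin{enumerate}
\item Every restriction with $i\le c/10$ literals belongs to $\Safe_i$.
\item Let $\pi\in\Safe_i$ with $i<K$, and let $x$ be unassigned by $\pi$. Then one of $\pi\cup\{x\}$ and $\pi\cup\{\neg x\}$ belongs to $\Safe_i$, or both belong to $\Safe_{i+1}$.
\item Let $\beta$ be a restriction obtained by adding at most two literals to a member of $\Safe_K$. Let $C_1,\dots,C_s$, with $s\le2^K$, have at most $n$ phases against $\beta$, and let each $C_i$ be a RUP consequence of $F\cup\{C_1,\dots,C_{i-1}\}$. Then $\beta$ falsifies no clause of $F\cup\{C_1,\dots,C_s\}$.
\end{enumerate}
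\end{lemma}

We prove Lemma~\ref{lem:key} in Appendix~\ref{app:key}. Here we use it to show that, along these restrictions, a run must branch like a DPLL tree. The two extra literals are what rules out any other backjump.

A moment of a run is \emph{$i$-safe} if its trail $\pi$ belongs to $\Safe_i$ and the clauses learned so far have at most $|\pi|$ phases against $\pi$. An \emph{episode for $\pi$} is an interval of the run that starts with trail $\pi$, keeps $\pi$ as a prefix of the trail throughout, and ends with a clause falsified by $\pi$ in the database.

\begin{lemma}\label{lem:episode}
In a restart-free run on $F$ that learns at most $2^K$ clauses, every episode that starts at an $i$-safe moment contains at least $2^{K-i}$ Learn steps.
\end{lemma}

\begin{proof}
We use induction on the number of variables that the initial trail $\pi$ leaves unassigned. Apply Lemma~\ref{lem:key}(3) to $\pi$ and to its extensions by one literal. It shows that $\pi$ is stable for the database when the episode starts. So the episode contains a Learn step, which settles the case $i=K$. Assume $i<K$.

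By stability, the first step is neither Propagate nor Learn. It is not Backjump, because $\pi$ remains a prefix. Hence it decides a literal $d$, and in particular $|\pi|<n$. Let $I$ be the longest part of the episode that begins just after this decision and keeps $\pi d$ as a prefix.

Since $\pi$ was stable, $\pi d$ falsifies no clause of $F$. Every clause learned during $I$ therefore respects $d$, as witnessed by the longer of $\pi d$ and the prefix given by $(\star)$. So the clauses learned by the end of $I$ have at most $|\pi|+1\le n$ phases against $\pi\cup\{\neg d\}$. By Lemma~\ref{lem:key}(3), at the end of $I$,
\begin{equation}\label{eq:two}
\text{no clause of the database is falsified by }\pi\cup\{\neg d,\neg\ell\}
\end{equation}
for any literal $\ell\ne\neg d$ that is unassigned by $\pi$.

Taking $\ell=d$ in (\ref{eq:two}) shows that the episode is not yet over. Its next step destroys the prefix $\pi d$ and keeps $\pi$, so it is a Backjump to a trail $\pi\ell$. By (\ref{eq:two}) we have $\ell=\neg d$, and the clause that justifies this step is falsified by $\pi d$.

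Thus $I$ is an episode for $\pi d$, and the part after the Backjump is an episode for $\pi\,\neg d$. Both start with the required bound on the number of phases. By Lemma~\ref{lem:key}(2), one of them starts at an $i$-safe moment or both start at $(i+1)$-safe moments. They are disjoint, so in either case induction gives $2^{K-i}$ Learn steps. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}, part (2)]
A refutation is an episode for the empty trail, and its first moment is $0$-safe. By Lemma~\ref{lem:episode} it cannot learn fewer than $2^K$ clauses. \qed
\end{proof}

\section{Separation for Drunk CDCL on Satisfiable Formulas}\label{sec:drunk}

A solver with non-deterministic values can guess a satisfying assignment, so for satisfiable formulas we return to the drunk model of~\cite{Li}. The lower bound there uses the fact that a backtracking solver must refute a trail in order to leave it. On tripwire formulas we can prove the corresponding statement for backjumping.

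\begin{theorem}\label{thm:drunk}
For $c=20\lceil\log n\rceil$, the formula $\Trip^+_{n,c}$ is satisfiable and has polynomial size, and the following hold.
\begin{enumerate}
\item $\conf{*,R}{ND,RD}$ finds a satisfying assignment in polynomial time, except with exponentially small probability.
\item $\conf{T}{ND,RD}$ and $\conf{J}{ND,RD}$ learn $2^{\Omega(n)}$ clauses before finding one, except with probability at most $n^{-2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The all-$1$ assignment makes every vertex active and every literal of a wired gate false, so it satisfies the formula. For each $i$, the formula $\Trip^+_{n,c}[\neg x_i]$ contains $\Trip_{n,c}[\neg x_i]$. Hence the unit clause $x_i$ has a derivation of polynomial length and width $6c+1$, and there is no other satisfying assignment. Part (1) follows from Lemma~\ref{lem:absorb} as before, since propagation sets every variable to 1 once all the clauses $x_i$ are absorbed.

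For part (2), let $j=c/10$. Every input clause has at least $c/4$ literals, so the first $j$ steps are decisions $\pi=d_1\cdots d_j$. Except with probability $2^{-j}\le n^{-2}$, one of them is a negative literal. Suppose that this happens and that the run finds the satisfying assignment after learning at most $2^K$ clauses.

Some Backjump must destroy the prefix $\pi$. Let the first such step produce the trail $d_1\cdots d_{i-1}\ell$. All clauses learned until then respect $d_i$, because $\pi$ falsifies no input clause. If $\ell\neq\neg d_i$, the clause that justifies the step contradicts Lemma~\ref{lem:key}(1) and (3) for $\beta=\{d_1,\dots,d_{i-1},\neg d_i,\neg\ell\}$. So $\ell=\neg d_i$, and that clause is falsified by $\pi$. The interval between the $j$th decision and this Backjump is therefore an episode for $\pi$, and it starts at a $j$-safe moment. By Lemma~\ref{lem:episode} it contains at least $2^{K-j}=2^{\Omega(n)}$ Learn steps. \qed
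\end{proof}

\section{Simulation Result for Solvers That May Ignore Conflicts}\label{sec:sim}

Buss, Hoffmann and Johannsen~\cite{BHJ} showed that regWRTI is equivalent to restart-free clause learning in which the solver may go on branching after a conflict. We need only a special form of these proofs.

A \emph{lemma tree} for $F$ is an ordered decision tree that queries no variable twice on a branch, with each leaf labelled by a clause that its branch falsifies. Each label is a clause of $F$ or a \emph{lemma}. A lemma is the resolvent of the labels of two sibling leaves further to the left, on the variable queried at their parent. Label each inner node with the union of its children's clauses, less the queried variable. The result is a regWRTI refutation of the same size.

\begin{theorem}\label{thm:sim}
Fix $k$. Every $k$-CNF formula with $n$ variables and a resolution refutation of length $S$ has a lemma tree, and hence a regWRTI refutation, of size polynomial in $n+S$.
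\end{theorem}

The proof is in Appendix~\ref{app:sim}. Below a falsified input clause the tree may query anything, because that clause closes every branch. It can then derive lemmas one after another, using $O(\log(n+S))$ variables as a counter. The difficulty is that the formula need not have any spare variables. We arrange an induction in which the values of the counter variables are already implied.

\begin{corollary}
Theorem~\ref{thm:main}(2) fails for fixed $c$ if $(\star)$ is removed from Definition~\ref{def:run}. Moreover, regWRTI has an exponential speed-up over $\conf{T}{ND,ND}$ and $\conf{J}{ND,ND}$.
\end{corollary}

\begin{proof}
For fixed $c$, Theorem~\ref{thm:sim} gives a polynomial-size lemma tree for $\Trip_{n,c}$. Traverse it depth first. Decide the left edges, backjump to the right edges, and learn the clause of each inner node on finishing its subtree. This obeys every rule except $(\star)$. The speed-up follows from Theorem~\ref{thm:main}(2). \qed
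\end{proof}

\section{Related Work}

\noindent{\bf Separations Involving Restarts.} The closest work is that of Li et al.~\cite{Li}, discussed in the introduction. Their VSIDS separation uses the pitfall formulas of Vinyals~\cite{Vin}, and it was later extended to partial resets of activities~\cite{Reset}. Ladder and pitfall formulas lure a particular heuristic into a hard subformula. Tripwire formulas likewise turn the solver's own behaviour against it, but they do so for every possible decision.

\smallskip\noindent{\bf Proof Systems for Solvers without Restarts.} Pool resolution~\cite{VG} and regWRTI~\cite{BHJ} were introduced to model such solvers. The formulas that separate regular from general resolution in~\cite{AJPU} have short proofs in both~\cite{BBJ,BK}. General simulations of resolution were known after adding variables and clauses to the input~\cite{HBPV,BHJ,BS}. In particular, Beame and Sabharwal~\cite{BS} obtain one for standard solvers by preprocessing, and Theorem~\ref{thm:main} shows that it cannot be had on the unchanged input. The idea of using a counter in place of restarts comes from these works. Theorem~\ref{thm:sim} finds the counter inside the given formula.

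\smallskip\noindent{\bf Origins of Our Techniques.} Our starting point is a pebbling formula~\cite{BW}. Reusing a few variables along an expander is Razborov's hardness condensation~\cite{Raz}; see also~\cite{BN}. It can force short proofs to be very deep~\cite{FPR}, and Buss and Thapen~\cite{BT} proposed formulas with this property as candidates for separating CDCL with and without restarts. We also use closures in expanders, in the spirit of~\cite{ABRW,Raz}, Cook's disjoint-paths argument for pyramids~\cite{Cook}, and the greedy removal of wide clauses~\cite{CEI,BW}. The new ingredients of the lower bound are the tripwires, the analysis by phases and the treatment of backjumps in Lemma~\ref{lem:episode}.

\section{Conclusions}

Standard CDCL solvers without restarts do not simulate resolution, even with optimal branching, and the gap can be as large as the number of variables permits. Thus the benefit of restarts is not confined to solvers with weak heuristics, as was suggested in~\cite{Li}. On bounded-width formulas the gap disappears if the solver may ignore conflicts, so regWRTI can greatly overestimate what a standard solver does between restarts.

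Some questions remain. We do not know whether Theorem~\ref{thm:sim} extends to formulas of unbounded width. Our lower bound is optimal in the number of variables, but we have not optimized it in terms of formula size. Our formulas also rely on a random expander and have large width, and an explicit 3-CNF example would be of interest.

\begin{thebibliography}{99}
\bibitem{ABRW} Alekhnovich, M., Ben-Sasson, E., Razborov, A., Wigderson, A.: Pseudorandom generators in propositional proof complexity. SIAM J. Comput. 34 (2004)
\bibitem{AJPU} Alekhnovich, M., Johannsen, J., Pitassi, T., Urquhart, A.: An exponential separation between regular and general resolution. Theory Comput. 3 (2007)
\bibitem{AFT} Atserias, A., Fichte, J.K., Thurley, M.: Clause-learning algorithms with many restarts and bounded-width resolution. J. Artif. Intell. Res. 40 (2011)
\bibitem{BKS} Beame, P., Kautz, H., Sabharwal, A.: Towards understanding and harnessing the potential of clause learning. J. Artif. Intell. Res. 22 (2004)
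\bibitem{BS} Beame, P., Sabharwal, A.: Non-restarting SAT solvers with simple preprocessing can efficiently simulate resolution. In: AAAI (2014)
\bibitem{BW} Ben-Sasson, E., Wigderson, A.: Short proofs are narrow---resolution made simple. J. ACM 48 (2001)
\bibitem{BN} Berkholz, C., Nordstr\"om, J.: Supercritical space-width trade-offs for resolution. arXiv:1612.07162 (2016)
\bibitem{BBJ} Bonet, M.L., Buss, S., Johannsen, J.: Improved separations of regular resolution from clause learning proof systems. J. Artif. Intell. Res. 49 (2014)
\bibitem{BHJ} Buss, S., Hoffmann, J., Johannsen, J.: Resolution trees with lemmas: resolution refinements that characterize DLL algorithms with clause learning. Log. Methods Comput. Sci. 4(4) (2008)
\bibitem{BK} Buss, S., Ko\l{}odziejczyk, L.A.: Small stone in pool. Log. Methods Comput. Sci. 10(2) (2014)
\bibitem{BT} Buss, S., Thapen, N.: A simple supercritical tradeoff between size and height in resolution. ECCC TR24-001 (2024)
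\bibitem{CEI} Clegg, M., Edmonds, J., Impagliazzo, R.: Using the Groebner basis algorithm to find proofs of unsatisfiability. In: STOC (1996)
\bibitem{Cook} Cook, S.A.: An observation on time-storage trade off. J. Comput. Syst. Sci. 9 (1974)
\bibitem{FPR} Fleming, N., Pitassi, T., Robere, R.: Extremely deep proofs. In: ITCS (2022)
\bibitem{HBPV} Hertel, P., Bacchus, F., Pitassi, T., Van Gelder, A.: Clause learning can effectively p-simulate general propositional resolution. In: AAAI (2008)
\bibitem{Li} Li, C., Fleming, N., Vinyals, M., Pitassi, T., Ganesh, V.: Towards a complexity-theoretic understanding of restarts in SAT solvers. In: SAT (2020). arXiv:2003.02323
\bibitem{Reset} Li, C., Liu, C., Chung, J., Lu, Z., Jha, P., Ganesh, V.: A reinforcement learning based reset policy for CDCL SAT solvers. arXiv:2404.03753 (2024)
\bibitem{MPR} Mull, N., Pang, S., Razborov, A.: On CDCL-based proof systems with the ordered decision strategy. SIAM J. Comput. 51 (2022)
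\bibitem{NOT} Nieuwenhuis, R., Oliveras, A., Tinelli, C.: Solving SAT and SAT modulo theories. J. ACM 53 (2006)
\bibitem{PD} Pipatsrisawat, K., Darwiche, A.: On the power of clause-learning SAT solvers as resolution engines. Artif. Intell. 175 (2011)
\bibitem{Raz} Razborov, A.: A new kind of tradeoffs in propositional proof complexity. J. ACM 63 (2016)
\bibitem{VG} Van Gelder, A.: Pool resolution and its relation to regular resolution and DPLL with clause learning. In: LPAR (2005)
\bibitem{Vin} Vinyals, M.: Hard examples for common variable decision heuristics. In: AAAI (2020)
\bibitem{Merge} Vinyals, M., Li, C., Fleming, N., Kolokolova, A., Ganesh, V.: Limits of CDCL learning via merge resolution. arXiv:2304.09422 (2023)
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:key}}\label{app:key}

We build partial assignments under which the active vertices appear to form a path. The first two claims let us control gates independently and move the path.

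Let $X$ be a set of at most $21W$ variables. For a set $Q$ of gates put
\[
f_X(Q)=|X\cup B(Q)|-\tfrac45c|Q| .
\]
Among the sets of at most $r$ gates that minimize $f_X$, let $\cl(X)$ be one of the largest size. Put $D(X)=X\cup B(\cl(X))$.

\begin{clm}\label{clm:closure}
Let $X\subseteq Y$ and $|Y|\le21W$.
\begin{enumerate}
\item $|\cl(X)|\le10|X|/c\le r/2<n$ and $|D(X)|\le9|X|$.
\item $\cl(X)\subseteq\cl(Y)$.
\item The gates $u\in\cl(Y)\setminus\cl(X)$ can be given pairwise disjoint subsets of $B_u\setminus D(X)$, each of size $4c/5$.
\item Every gate with more than $c/5$ of its variables in $X$ belongs to $\cl(X)$.
\end{enumerate}
\end{clm}

\begin{proof}
Let $Q=\cl(X)$ and $Q'=\cl(Y)$. By (\ref{eq:exp}),
$c|Q|/10\le f_X(Q)\le f_X(\emptyset)=|X|$.
Since $|D(X)|=f_X(Q)+4c|Q|/5$, item 1 follows.

The sets $X\cup B(Q)$ and $Y\cup B(Q')$ have union $Y\cup B(Q\cup Q')$, and their intersection contains $X\cup B(Q\cap Q')$. Hence
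\[
f_Y(Q\cup Q')+f_X(Q\cap Q')\le f_Y(Q')+f_X(Q).
\]
As $f_X(Q\cap Q')\ge f_X(Q)$ and $|Q\cup Q'|\le r$, the set $Q\cup Q'$ minimizes $f_Y$. The choice of $Q'$ gives item 2.

Let $Q''$ be disjoint from $Q$, with $|Q''|\le r/2$. The inequality $f_X(Q\cup Q'')\ge f_X(Q)$ says that $|B(Q'')\setminus D(X)|\ge4c|Q''|/5$. Hall's theorem gives item 3, and the case $|Q''|=1$ gives item 4. \qed
\end{proof}

\begin{clm}\label{clm:reroute}
Let $P$ be a path, $Z$ a set of fewer than $n$ vertices, and $0\le b\le H-n$. There is a path $P'$ that agrees with $P$ down to depth $b$, such that every vertex of $P'\cap Z$ lies on $P$ at depth less than $b+n$.
\end{clm}

\begin{proof}
From each vertex of $P$ at depths $b,\dots,b+n-1$, draw a straight ray to depth $H$ in the direction that $P$ does not take there. Exclude the starting vertex from the ray. If $P$ increases a coordinate at some vertex, the ray from that vertex keeps the old value of the coordinate, and all later rays have a larger value. So the $n$ rays are disjoint, and one of them avoids $Z$. Follow $P$ and then that ray. \qed
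\end{proof}

Suppose that some bands have been declared \emph{armed}, and call their wired gates armed as well. A path $P$ \emph{lights} one gate at each of its vertices: the wired gate if the vertex is in an armed band, and the plain gate otherwise. All other gates are \emph{unlit}.

\begin{definition}
A \emph{state on $X$} consists of a path $P$, an assignment $\alpha$ to $D(X)$, and pairwise disjoint sets $O_u\subseteq B_u$ for $u\in\cl(X)$, such that:
\begin{enumerate}
\item under $\alpha$, the literals of $L_u$ on the variables $O_u$ are all true if $u$ is lit, and all false if $u$ is unlit;
\item $|O_u|>c/2$ if $u$ is armed and unlit, and $|O_u|>3c/4$ otherwise.
\end{enumerate}
Its \emph{reach} is the greatest depth of a vertex of $P$ that has a gate in $\cl(X)$, or $0$ if there is none.
\end{definition}

By Claim~\ref{clm:closure}(2), a state on $Y$ can be \emph{shrunk} to a state on any $X\subseteq Y$ by discarding gates and variables. This does not increase the reach. The next claim goes in the other direction.

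\begin{clm}\label{clm:extend}
Take a state on $X$ with assignment $\alpha$ and reach at most $b\le H-n$. Let $Y\supseteq X$ with $|Y|\le21W$. There is a state on $Y$ of reach less than $b+n$ whose assignment extends $\alpha$, and the value of one variable of $Y\setminus D(X)$ may be prescribed. The gates of $\cl(X)$ keep their sets $O_u$ and stay lit or unlit as before. The new sets $O_u$ avoid $D(X)$ and have size at least $4c/5-1$.
\end{clm}

\begin{proof}
Apply Claim~\ref{clm:reroute} at depth $b$, where $Z$ consists of the vertices with a gate in $\cl(Y)$. Consider a vertex with a gate in $\cl(X)$. If it was on the path, it has depth at most $b$ and stays on. If it was off the path, it stays off. Give the new gates the sets from Claim~\ref{clm:closure}(3), less the prescribed variable, and assign these sets as the new path requires. Give the prescribed variable its value and assign the rest of $D(Y)\setminus D(X)$ arbitrarily. \qed
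\end{proof}

\begin{clm}\label{clm:sound}
Suppose that a state on $X$ has reach less than $H$ and that its assignment $\alpha$ makes the label of every armed band true. Then $\alpha$ satisfies every clause of $F$ whose variables lie in $X$.
\end{clm}

\begin{proof}
Every clause of $\Trip^+_{n,c}$ contains one of $\Trip_{n,c}$, so consider a clause of the latter. By Claim~\ref{clm:closure}(4), all gates of its constraint lie in $\cl(X)$. Such a gate is true under $\alpha$ exactly when it is lit. So a vertex occurring in a root, step or bottom constraint is active exactly when it lies on $P$. The root and step constraints hold because $P$ is a path, and the bottom constraints hold because the reach is less than $H$.

A tripwire clause of an armed gate is satisfied by its label. Any other wired gate is unlit and has more than $3c/4$ false literals, so it does not have $c/4$ true ones. \qed
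\end{proof}

\begin{proof}[of Lemma~\ref{lem:key}]
To begin with, no band is armed. Let $\Safe_i$ consist of all subsets of the assignments of those states that have $|X|\le i$, reach at most $in$, and $|O_u|\ge4c/5-1$ for every $u\in\cl(X)$.

For property 2, take a state that witnesses $\pi\in\Safe_i$. If $x\in D(X)$, use its value under $\alpha$. Otherwise Claim~\ref{clm:extend}, with $Y=X\cup\{x\}$, allows both values. For property 1, note that $\cl(X)=\emptyset$ and $D(X)=X$ whenever $|X|<c/10$. So, starting from $X=\emptyset$, we can prescribe the values of any $c/10$ variables one at a time.

We prove property 3 in four steps.

\smallskip\noindent{\bf Step 1: Making $\beta$ true.} Take a state that witnesses the given member of $\Safe_K$, and extend it to include the variables of the added literals. If an added literal is false, flip its variable and remove that variable from any set $O_u$ containing it. Every $O_u$ still has at least $4c/5-3>3c/4$ elements. So we have a state whose assignment contains $\beta$.

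\smallskip\noindent{\bf Step 2: Satisfying wide clauses.} Call a clause \emph{wide} if it has more than $10W$ literals. No clause of $F$ is wide. As long as $|X|\le W$, each wide $C_i$ has more than $W$ literals on variables outside $D(X)$. Hence some literal outside $D(X)$ occurs in at least a fraction $W/(2n)$ of the wide $C_i$ that are not yet satisfied. Add its variable to $X$ and make it true, using Claim~\ref{clm:extend}. After at most $\lfloor W/2\rfloor$ rounds all wide $C_i$ are satisfied, because
\[
2^K\exp\Big(-\frac{W\lfloor W/2\rfloor}{2n}\Big)<1 .
\]
Throughout, $|X|\le K+2+W/2\le W$. We end with a state on a set $X_0$, with assignment $\alpha_0\supseteq\beta$ and reach at most $Wn<n^2$.

\smallskip\noindent{\bf Step 3: Arming bands.} Let $d_1,\dots,d_m$ be the literals of the phases, where $m\le n$. For each $j$, arm the band labelled $\neg d_j$ in the $j$th deepest tier, and let $b_j$ be its least depth. Then $n^2\le b_j\le H-2n$, and $b_{j'}\ge b_j+2n$ for $j'<j$. All armed labels are true under $\alpha_0$. The state on $X_0$ remains a state, because its reach is less than $n^2$.

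Call a state on $X$ \emph{anchored} if $X\supseteq X_0$, its assignment extends $\alpha_0$, and $O_u$ avoids $D(X_0)$ for every lit armed gate $u\in\cl(X)$. The state on $X_0$ is anchored, as it has no such gate. Extending a state, or shrinking it to a superset of $X_0$, preserves this property.

\smallskip\noindent{\bf Step 4: Descending through the clauses.} Call a clause $C$ of phase $j$ \emph{exposed} if it is not wide and is falsified by an anchored state on $X_0\cup\vars(C)$ of reach less than $b_j+n$. We claim that no clause is exposed.

Suppose that $C$ is the first exposed clause. Let $j$ be its phase and $\alpha$ the assignment of a state that exposes it. Since $C$ is a RUP consequence, some clause $C'$, either in $F$ or earlier than $C$, is unit or falsified under $\alpha$. This clause is not satisfied by $\alpha_0$, so it is not wide. Extend the state to $X_0\cup\vars(C)\cup\vars(C')$, which has at most $21W$ elements, making the unassigned literal of $C'$ false if there is one. Then shrink it to $X'=X_0\cup\vars(C')$. The result is an anchored state that falsifies $C'$ and has reach less than $b_j+2n\le H$.

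By Claim~\ref{clm:sound}, $C'\notin F$. If $C'$ were in an earlier phase, it would be exposed. So $C'$ is in phase $j$ and respects $d_j$. We now reduce the reach while keeping $C'$ false.

Apply Claim~\ref{clm:reroute} at depth $b_j$, where $Z$ consists of the vertices with a gate in $\cl(X')$. No unlit gate of $\cl(X')$ becomes lit. A gate $u\in\cl(X')$ that ceases to be lit has depth between $b_j$ and $b_j+2n-1$. It is therefore a wired gate in the armed band labelled $\neg d_j$.

For such a gate, at most $c/4$ variables of $O_u$ occur in $C'$. Otherwise $C'$ would contain the negations of $c/4+1$ literals of $L_u$, since $C'$ is false and the literals of $L_u$ on $O_u$ are true. The restriction witnessing that $C'$ respects $d_j$ would then contain $d_j$ and $c/4$ literals of $L_u$. It would falsify a tripwire clause, which is not allowed.

For each such $u$, replace $O_u$ by $O_u\setminus\vars(C')$ and flip all variables in this smaller set. It has more than $3c/4-c/4=c/2$ elements, as an armed unlit gate requires. The flips do not touch $\vars(C')$, $D(X_0)$ or the set of any other gate. With the new path we have an anchored state on $X'$ that falsifies $C'$ and has reach less than $b_j+n$. So $C'$ is exposed, contrary to the choice of $C$. This proves the claim.

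\smallskip
Finally, suppose that $\beta$ falsifies a clause $C$ of $F\cup\{C_1,\dots,C_s\}$. Then $\alpha_0$ falsifies $C$, so $C$ is not wide. Extend the state on $X_0$ to $X_0\cup\vars(C)$. The result is anchored and has reach less than $n^2+n$. If $C\in F$ this contradicts Claim~\ref{clm:sound}, and otherwise $C$ is exposed. \qed
\end{proof}

\section{Proof of Theorem~\ref{thm:sim}}\label{app:sim}

The notation of this appendix is independent of Section~\ref{sec:main}. We build the tree from left to right. A restriction is \emph{refuted} once it falsifies a clause of $F$ or a lemma that has already been derived. A \emph{task} is a pair $(\tau,x)$, where the restriction $\tau$ leaves the \emph{pivot} $x$ unassigned. It is \emph{ready} if $\tau\cup\{x\}$ and $\tau\cup\{\neg x\}$ are both refuted. A \emph{workspace} is a node whose branch falsifies a clause of $F$.

\begin{clm}\label{clm:batch}
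Let $I$ be a set of variables that are unassigned at a workspace. Take at most $2^e$ ready tasks $(\tau,x)$. Suppose that each $\tau$ is consistent with the branch and leaves at least $e$ variables of $I$ unassigned, and that no pivot is on the branch or in $I$. Then a subtree of size $O(n2^e)$ at the workspace refutes every $\tau$.
\end{clm}

\begin{proof}
Greedily choose distinct assignments to $I$, one consistent with each $\tau$. Query $I$ in a fixed order, following only the chosen assignments. Continue each chosen branch with the remaining literals of its $\tau$. If $\tau$ is not yet refuted, the clauses that refute $\tau\cup\{x\}$ and $\tau\cup\{\neg x\}$ both mention $x$. Query $x$ and label the two leaves with them. Their resolvent is a lemma falsified by $\tau$. Label all other leaves with the clause falsified at the workspace. \qed
\end{proof}

To use this claim we need refutations that leave enough variables unassigned. Given a formula $G$ and a list of tasks, a restriction is \emph{covered} if it falsifies a clause of $G$ or contains the restriction of a listed task. A \emph{plan} for $G$ is a list that covers the empty restriction and in which, for each task $(\tau,x)$, the preceding part of the list covers $\tau\cup\{x\}$ and $\tau\cup\{\neg x\}$.

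\begin{clm}\label{clm:plan}
Let $G$ be a $q$-CNF formula over $m$ variables with a resolution refutation $\Pi$ of length at most $T$, where $T\ge2$. Let $t=\lceil2\log T\rceil$ and suppose that $m\ge6(e+t+q)$. Then $G$ has a plan with at most $(q+1)T\binom{e+t}{t}$ tasks, each of which leaves at least $e$ variables besides its pivot unassigned.
\end{clm}

\begin{proof}
We truncate the recursion of~\cite{CEI,BW}. Call a clause of $\Pi$ \emph{full} if it omits at most $e+t$ variables. Grow an auxiliary binary tree of restrictions. Stop at a node if it has taken $e$ right turns or satisfies every full clause. Otherwise choose an unassigned literal that occurs in at least a third of the unsatisfied full clauses, and make it true on the left and false on the right.

A branch has at most $t$ left turns and stops at the $t$th, since $T(2/3)^t<1$. So the tree has at most $\binom{e+t}{t}$ leaves. The required literal exists because each unsatisfied full clause has at least $m-2(e+t)\ge2m/3$ unassigned literals.

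Process the leaves from left to right. At a leaf, let $\lambda$ and $\rho$ be the sets of literals made true by its left and right turns, respectively. We add tasks that cover $\lambda$. This suffices, as the last leaf has $\lambda=\emptyset$. For each $p\in\rho$, the restriction $\lambda\cup\{\neg p\}$ is already covered, by the last leaf of the left subtree at that turn.

For the clauses $C$ of $\Pi$ that are not satisfied by $\lambda\cup\rho$, we cover $\tau_C=\lambda\cup\neg(C[\lambda\cup\rho])$ in order.
\begin{itemize}
\item If $C\in G$, use as pivots, one at a time, the variables of $C$ that $\rho$ assigns. Any disagreement with $\rho$ is covered, and full agreement falsifies $C$. This takes at most $q$ tasks, each mentioning at most $t+q$ variables.
\item If $C$ is a resolvent on a variable assigned by $\lambda\cup\rho$, then $\tau_C\supseteq\tau_{C'}$ for an unsatisfied premise $C'$. No task is needed.
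\item If $C$ is a resolvent on another variable $x$, add $(\tau_C,x)$. Either $|\rho|=e$, and the variables of $\rho$ are unassigned in $\tau_C$, or $C$ is not full, and $\tau_C$ omits more than $e$ variables.
\end{itemize}
When $C$ is the empty clause, $\tau_C=\lambda$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:sim}]
We use induction on $k$. A formula containing the empty clause is trivial, which settles $k=0$. Put
\[
q=k2^k,\quad T=(n+S)^{2^k},\quad t=\lceil2\log T\rceil,\quad h=4at,\quad e=kh,\quad E=2k(q+1)+1 .
\]
Here $a$ is a constant, depending on $k$, so large that $n$ and $(q+1)T\binom{e+t}{t}$ are at most $2^{h/4}$, and that $2^{e+h/4}\exp(-2^{h/2})<1$. It exists because $\binom{e+t}{t}\le(3(4ak+1))^t$. Note that $h=O(\log(n+S))$. We may assume that $n$ exceeds any given constant multiple of $h$, since otherwise the complete decision tree has polynomial size.

Suppose that $F$ does not contain $Ee+h$ clauses on pairwise disjoint sets of variables. Then a maximal such family has $O(h)$ variables, and these meet every clause. Query them all, and apply induction to the resulting $(k-1)$-CNF formulas. So we may assume that $F$ has variable-disjoint clauses $A_1,\dots,A_{Ee}$ and $B_1,\dots,B_h$. Let $V$ be the set of literals in $B_1,\dots,B_h$, so that $|V|\le e$.

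\smallskip\noindent{\bf The spine.} For $i=1,\dots,E|V|$, the tree queries all variables of $A_i$. The assignment that falsifies $A_i$ comes first and leads to a workspace. Every other assignment continues with $A_{i+1}$. This \emph{spine} has $2^{O(h)}$ nodes. Divide the indices $i$ into $|V|$ consecutive \emph{epochs} of length $E$. We fill the workspaces so that the following invariant holds.
\begin{quote}
When the spine reaches a node $\sigma$ after $j$ epochs, $\sigma\cup\neg Z$ is refuted for every $Z\subseteq V$ with $|V\setminus Z|=j$.
\end{quote}
This is true for $j=0$. For $j=|V|$ it provides labels for the final nodes of the spine, which completes the tree.

Consider epoch $j\ge1$, starting at a node $\sigma_0$. If $Z$ contains some $B_i$, there is nothing to do. So we treat only sets $Z$ with $|V\setminus Z|=j\ge h$. Let $Y$ be the set of variables of the last clause $A_i$ of the epoch, and let $\sigma\supseteq\sigma_0$ be a spine node just before $Y$ is queried. Let $G$ be $F$ restricted by $\sigma\cup\neg Z\cup(V\setminus Z)$.

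The variables $Y$ are unavailable in the last workspace, so we eliminate them. Let $G^Y$ consist of the non-tautological clauses $\bigvee_\eta C_\eta$, where $\eta$ ranges over the assignments to $Y$ and $C_\eta\in G[\eta]$. This is a $q$-CNF formula with a refutation of length at most $T$. Indeed, fix a refutation of length at most $S$ for each $G[\eta]$, and consider all non-tautological disjunctions of one clause from each. If a disjunct is a resolvent, replace it by each of its premises in turn. The disjunction follows from the two results by resolution and weakening, or from one of them by weakening if the other is a tautology.

\smallskip\noindent{\bf The first $E-1$ workspaces.} These refute $\sigma\cup\neg Z\cup\neg C$ for all choices of $\sigma$, $Z$ and $C\in G^Y$. The clause $C$ comes from clauses $F_\eta\in F$, one for each $\eta$, which together have at most $q$ variables. Let $\tau$ consist of $\sigma_0\cup\neg Z\cup\neg C$ and the values that $\sigma$ gives to these variables. It suffices to refute $\tau$.

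Consider the decision tree that starts from $\tau$, queries $Y$, and on outcome $\eta$ queries the variables of $F_\eta$ that occur in $V\setminus Z$. It has depth at most $2k$. If a leaf makes a literal of $V\setminus Z$ false, it is refuted by the invariant at $\sigma_0$. Otherwise it falsifies $F_\eta$. So the inner nodes are tasks, which become ready in $2k$ rounds from the bottom up.

Devote $q+1$ consecutive indices $i$ of the epoch to each round. Over all $\sigma$, $Z$ and $C$ there are at most $2^{e'}$ tasks, where $e'=O(h)$. Give each of the $E-1$ indices its own set $I_i$ of $e'$ variables outside the chosen disjoint clauses, with these sets pairwise disjoint. For any task, one of the $q+1$ indices $i$ of its round has $\vars(A_i)\cup I_i$ disjoint from the variables of its clauses $F_\eta$. The task is consistent with the branch of the $i$th workspace on the way to $\sigma$, and its pivot is unassigned there. We carry it out in that workspace, using Claim~\ref{clm:batch} with $I=I_i$.

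\smallskip\noindent{\bf The last workspace.} Let $U$ be the set of variables outside $\sigma$, $Y$ and $V$. For each $Z$, take a plan for $G^Y$ over $U$ from Claim~\ref{clm:plan}, and add $\sigma\cup\neg Z$ to the restriction of each task. By the previous part, these tasks become ready in order, and carrying them out refutes $\sigma\cup\neg Z$.

In the last workspace, query all variables of $V$. This gives a sequence of workspaces, one for each assignment $\gamma$ to these variables. Choose a variable $x_\gamma\in U$ for each. At $\gamma$, consider every $Z$ with $\neg Z\subseteq\gamma$, and carry out the next task of its plan if that task has pivot $x_\gamma$. There are at most $2^e$ such tasks, and they do not mention $Y$ or the variables of $V\setminus Z$. So Claim~\ref{clm:batch} applies with $I=U\setminus\{x_\gamma\}$.

It remains to choose the $x_\gamma$ so that every plan is finished. Choose them independently and uniformly. Each $Z$ is served by at least $2^h$ workspaces, and its plan has at most $2^{h/4}$ tasks. Allot $2^{3h/4}$ consecutive ones of these workspaces to each task. The probability that none of them offers the pivot of that task is at most $(1-1/n)^{2^{3h/4}}\le\exp(-2^{h/2})$. A union bound over at most $2^{e+h/4}$ tasks shows that some choice finishes every plan. This establishes the invariant for epoch $j$.

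The subtree at each workspace of the spine has size $n2^{O(h)}$. Hence the whole tree has size polynomial in $n+S$. \qed
\end{proof}

\end{document}
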